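\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\Sh}{\mathcal{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}

\title{A log-free density theorem and lifting at the critical scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a log-free form of Sarnak's spherical density conjecture at the archimedean place for all principal congruence subgroups of $\SL_n(\Z)$. We show that almost every element of $\SL_n(\Z/q\Z)$ has a lift of norm at most $Rq^{1+1/n}$ as soon as $R\to\infty$, however slowly. At this scale we also find the variance of the number of lifts about a random base point: it is that of a Poisson distribution. These results come from an asymptotic evaluation of the geometric side of the trace formula at the critical length.
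\end{abstract}

\maketitle

\section{Introduction}

\subsection{Log-free density theorems}

In the theory of primes, the zero density estimates of the usual kind determine exponents. Finer questions depend on the zeros at distance about $1/\log q$ from the edge of the critical strip, about which an estimate with a spare factor $q^{\varepsilon}$ says nothing. For these one needs the \emph{log-free} estimates that Linnik introduced for the least prime in a progression \cite[Chapter 18]{IK}. Finer still is the asymptotic evaluation of the variance of primes in progressions, which is tied to the vertical distribution of zeros. In this paper we take the corresponding two steps for automorphic forms on $\SL_n$.

Fix $n\ge 3$. Let $G=\SL_n(\R)$ and $\Gamma=\SL_n(\Z)$, and let $\Gamma(q)$ be the principal congruence subgroup of level $q$. Its index is
\begin{equation}\label{index}
V=q^{n^2-1}\prod_{p\mid q}\prod_{j=2}^n(1-p^{-j})\asymp q^{n^2-1}.
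\end{equation}
Let $\mathcal F_q(M)$ be a maximal orthonormal system of cuspidal joint eigenfunctions $\varpi$ on $\Gamma(q)\backslash G/\SO_n$ with spectral parameter $\|\mu_\varpi\|\le M$. The parameter is normalized to be purely imaginary in the tempered case. Put $\sigma_\varpi=\max_j|\Re\mu_{\varpi,j}|$.

The density conjecture of Sarnak and Xue \cite{SX} asks for the bound $V^{1-2\sigma/(n-1)+\varepsilon}$ on the number of $\varpi$ with $\sigma_\varpi\ge\sigma$. After Blomer's work \cite{Bl} on $\Gamma_0(q)$, it was proved by Assing and Blomer \cite{AB} for squarefree $q$, and by Assing, Blomer and Nelson \cite{ABN} for all $q$. We show that it holds with no loss at all.

\begin{theorem}\label{thm:density}
There is a constant $K$, depending only on $n$, such that for all $q\in\mathbb N$, $M\ge2$ and $\sigma\ge0$ we have
\[
\#\{\varpi\in\mathcal F_q(M):\sigma_\varpi\ge\sigma\}\ll_n M^K\,V^{1-\frac{2\sigma}{n-1}}.
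\]
\end{theorem}

For fixed $\sigma>0$ the bound of \cite{ABN} has a better exponent. The new range is $\sigma=o(1)$, and above all $\sigma\asymp1/\log q$, where the earlier bounds are trivial.

\subsection{The methods}

Write $\|\cdot\|$ for the operator norm. For $T\ge2$ and $0<c<1$ let
\[
B(T,c)=\{g\in G:\|g\|\le T,\ \|g^{-1}\|\ge cT^{n-1}\}.
\]
This is the norm ball with a proportion $O(c^2)$ removed. Let $X=\Gamma\backslash G$, and let $X(Z)$ be the set of $x\in X$ such that the lattice $x^{-1}\Z^n$ has $n$ independent vectors of length at most $Z$. All our results follow from one asymptotic formula.

\begin{theorem}\label{thm:main}
Fix $R\ge1$ and $0<c<1$. Let $B=B(T,c)$ with $2\le T\le Rq^{1+1/n}$, and put $F(g)=\vol(B\cap gB)/\vol(B)$. Then, as $q\to\infty$ and uniformly in $T$,
\[
\int_{X(q^{n^2})}\ \sum_{1\ne\delta\in\Gamma(q)}F(x^{-1}\delta x)\dd x=\frac{\vol(B)}{V}+o(1).
\]
\end{theorem}

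The right hand side is the contribution of the constant function. So, up to and including the length at which the constant function catches up with the identity term, the rest of the spectrum behaves in this trace formula like the Plancherel measure.

The proofs in \cite{AB,ABN} use the Kuznetsov formula and remove its harmonic weights at the cost of $q^\varepsilon$. We use neither Kloosterman sums nor Whittaker functions, and instead sort the matrices $\delta$ by their characteristic polynomials. The underlying congruence extends the relation $\operatorname{tr}\delta\equiv2\pmod{q^2}$ used in \cite{SX}; see \cite{FHMM} for density theorems for forms of $\SL_2$ obtained from the trace formula, and \cite{FLN} for the use of characteristic polynomials as coordinates on the geometric side. There are three steps.

First, a matrix with a cyclic vector is counted together with such a vector. This is the unfolding of Jacquet and Zagier \cite{JZ} (cf.\ also \cite{ELMV}), and it leads to zeta functions of orders as in \cite{Yu}. For irreducible polynomials it gives a mass formula of the type in \cite{BR}. By averaging over the length of the vector we also get a bound that is uniform in the polynomial, with no separability assumption. (For uniform bounds at a fixed base point, by a different method, see \cite{BGS}.)

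Secondly, the matrices in the support of $F$ are bounded perturbations of matrices of rank one. This forces a matrix $\delta\in\Gamma(q)$ without a cyclic vector to fix a plane pointwise, and we bound the contribution of such matrices by parabolic descent.

Thirdly, we average a singular series over a thin set of polynomials. Small primes are controlled by a theorem of Cluckers, Glazer and Hendel \cite{CGH}, and large primes by a theorem of Lemke Oliver, Thorner and Zaman \cite{LTZ}.

\subsection{Lifting at the critical scale}

Let $\mathfrak p(q,T)$ be the proportion of elements of $\SL_n(\Z/q\Z)$ that have a lift to $\Gamma$ of norm at most $T$. By \cite{DRS}, the mean number of such lifts is
\[
\lambda(q,T)=V^{-1}\#\{\gamma\in\Gamma:\|\gamma\|\le T\}\asymp\big(T/q^{1+1/n}\big)^{n(n-1)},
\]
and trivially $\mathfrak p\le\lambda$. Sarnak's optimal lifting conjecture \cite{Sa,GK} says that $\mathfrak p\to1$ for $T=q^{1+1/n+\varepsilon}$. This is now a theorem \cite{AB,JK,ABN}, while the worst case has exponent $2$ by Kamber and Varj\'u \cite{KV}. We prove that the transition from ``almost none'' to ``almost all'' takes place within constant multiples of the pigeonhole bound.

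\begin{theorem}\label{thm:lift}
The following hold with implied constants depending only on $n$.

{\rm(a)} For $R\ge1$ and $q\ge q_0(R)$ we have $\mathfrak p(q,Rq^{1+1/n})=1-O(R^{-n(n-1)})$.

{\rm(b)} If $T\to\infty$ and $T\le q^{1+1/n}$, then $\mathfrak p(q,T)=\lambda\big(1+O(\lambda)+o(1)\big)$, where $\lambda=\lambda(q,T)$.

\noindent In particular, as $q,T\to\infty$ we have $\mathfrak p\to1$ whenever $\lambda\to\infty$, and $\mathfrak p\sim\lambda$ whenever $\lambda\to0$.
\end{theorem}

Inside the window we obtain an asymptotic formula for the second moment.

\begin{theorem}\label{thm:poisson}
Let $B$ be as in Theorem \ref{thm:main}. Choose $x$ and $y$ independently and uniformly in $\Gamma(q)\backslash G$, with $x$ conditioned to lie above $X(q^{n^2})$. Put
\[
\mathcal N(x,y)=\#\{\gamma\in\Gamma(q):x^{-1}\gamma y\in B\},\qquad \lambda_B=\frac{\vol(B)}{\vol(\Gamma(q)\backslash G)}.
\]
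Then $\mathcal N$ has mean $\lambda_B$ and variance $(1+o(1))\lambda_B$ as $q\to\infty$.
\end{theorem}

The conditioning removes an event of probability $o(1)$. The Ramanujan conjecture does not by itself give such a formula, because the variance also depends on the imaginary parts of the spectral parameters at scale $1/\log q$. For Ramanujan graphs, the analogous questions about the window and the variance were studied by Nestoridi and Sarnak \cite{NS}.

We state the limits of these results. They give no new bound for an individual cusp form, and Theorem \ref{thm:density} treats only the archimedean place. We prove two Poisson moments and not a Poisson limit law. Theorem \ref{thm:poisson}, unlike Theorem \ref{thm:lift}, involves an average over the base point.

\subsection{Some remarks on the exponents}

Let $T\asymp q^{1+1/n}$ and write $\delta=1+qY$. The coefficients of the characteristic polynomial of $\delta$ are $O(T^n)=O(q^{n+1})$. So the $j$-th coefficient for $Y$ is $O(q^{n+1-j})$ for $2\le j\le n$, and the first is determined by $\det\delta=1$. This leaves about $q^{n(n-1)/2}$ polynomials. The substitution $\delta=1+qY$ gives each of them the weight $q^{-n(n-1)/2}$, so the total is of size $1$. Every free coefficient still runs over at least about $q$ values, which is why the singular series can be averaged. Matrices with a fixed space of dimension $k$, where $2\le k<n$, contribute at most about $q^{-k}$.

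\medskip

\textbf{A roadmap:} Section \ref{sec:notation} fixes notation and collects the local results. Section \ref{sec:regular} treats matrices with a cyclic vector and Section \ref{sec:singular} the others. Section \ref{sec:series} averages the singular series and proves Theorem \ref{thm:main}. Section \ref{sec:appl} deduces the other three theorems.

\section{Basic notation}\label{sec:notation}

\subsection{Conventions and measures}

The letter $K$ denotes a constant depending only on $n$, which may change from line to line. We put $L=\log q$ and assume that $q$ is large. For $1\le m\le n$ we write $G_m$, $\Gamma_m(q)$, $X_m$, $X_m(Z)$ for the objects attached to $\SL_m$. The singular values of $g$ are $\alpha_1(g)\ge\alpha_2(g)\ge\cdots$.

Write an invertible real matrix as $u^{1/m}g$ with $u>0$ and $|\det g|=1$. We normalize the Haar measure so that Lebesgue measure is $u^{m-1}\dd u\dd g$. Then
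\[
\omega:=\vol(X)=\zeta(2)\cdots\zeta(n).
\]
In Cartan coordinates, Haar measure on $G$ has density $O(\prod_{j<n}(\alpha_1\cdots\alpha_j)^2)$ with respect to the variables $\log(\alpha_1\cdots\alpha_j)$. Since $\|g^{-1}\|=\alpha_1\cdots\alpha_{n-1}$, this gives
\begin{equation}\label{skew}
\vol\{g\in G:\|g\|\le T,\ \|g^{-1}\|\le cT^{n-1}\}\ll c^2T^{n(n-1)}.
\end{equation}
In the same coordinates one sees that $\vol B(T,c)\asymp T^{n(n-1)}$, uniformly for $c\le1/2$.

\subsection{Orbital integrals}

Let $\chi(Y)$ be the characteristic polynomial of an $m\times m$ matrix $Y$. A vector $v$ is \emph{cyclic} for $Y$ if $\det(v,Yv,\dots,Y^{m-1}v)\ne0$. We call $Y$ \emph{regular} if it has a cyclic vector, or equivalently if all its eigenspaces over an algebraic closure are lines. In that case the non-cyclic vectors lie in at most $m$ proper subspaces.

Let $e$ be the first basis vector, and let $C_P$ be the companion matrix of a monic polynomial $P$, so that $e,C_Pe,\dots,C_P^{m-1}e$ is the standard basis. The map
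\begin{equation}\label{cyclic}
(g,P)\mapsto(Y,v)=(gC_Pg^{-1},ge)
\end{equation}
is an isomorphism over $\Z$ from $\GL_m\times\mathbb A^m$ to the scheme of cyclic pairs, with inverse given by $g=(v,Yv,\dots,Y^{m-1}v)$ and $P=\chi(Y)$. Its Jacobian is a unit, hence a power of $\det g$ up to sign. Equivariance under $\GL_m$ shows that it is $\pm(\det g)^{1-m}$.

Over $k=\R$ or $\Q_p$, let $\Or_P(H)$ be the integral of a function $H\ge0$ over the regular matrices in $\chi^{-1}(P)$ against the Gelfand--Leray form $\mathrm dY/\mathrm dP$. By \eqref{cyclic}, for $\Phi\ge0$ on $k^m$ we have
\begin{equation}\label{orb}
\Or_P(H)\int_{k^m}\Phi=\int_{M_m(k)}H(gC_Pg^{-1})\Phi(ge)|\det g|^{1-m}\dd g,
\end{equation}
where here $\mathrm dg$ is additive Haar measure. For a function $F\ge0$ on $G_m$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int_{P(0)=(-1)^m}\Or_P(F)\dd P=\int_{G_m}F(g)\dd g .
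\end{equation}

\subsection{The real place}

Let $\Xi_m$ be the Harish-Chandra function of $G_m$. Fix $C\ge1$, and for $s\ge2$ put
\[
\Sh_m(s)=\{g\in G_m:\|g^{\pm1}\|\le s,\ \alpha_2(g^{\pm1})\le C\},\qquad f_m=\Xi_m\cdot1_{\Sh_m(s)} .
\]
(For $m=1$ the condition on $\alpha_2$ is void.) If $g\in\Sh_m(s)$, all exterior powers of $g$ have norm $O(s)$. Hence all coefficients of $\chi(g)$ are $O(s)$.

We use two theorems of Harish-Chandra \cite{HC} about the function $\Xi^\ast(g)=\Xi_m(g)(1+\log\|g\|)^{-K}$, with $K$ large. The first says that its orbital integrals at regular semisimple elements, multiplied by the square root of the Weyl discriminant, are bounded. By the Weyl integration formula, this means that $\Or_P(\Xi^\ast)\ll1$ for squarefree $P$. By \eqref{orb} and Fatou's lemma the bound persists for every $P$. Hence
\begin{equation}\label{HC1}
\Or_P(f_m)\ll(\log s)^K .
\end{equation}
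The second says that the normalized constant term of $\Xi^\ast$ along a parabolic subgroup is bounded by a multiple of the Harish-Chandra function of the Levi subgroup. Singular values do not increase on passing to a submatrix. So for $m=k+r$ and $g\in G_r$ we get
\begin{equation}\label{HC2}
\int_{M_{k\times r}(\R)}f_m\begin{pmatrix}1_k&z\\0&g\end{pmatrix}\dd z\ll(\log s)^Kf_r(g).
\end{equation}

The function $F$ of Theorem \ref{thm:main} is the matrix coefficient of an $\SO_n$-fixed unit vector in $L^2(G)$, so $F\le\Xi_n$ by \cite{CHH}. Every $b\in B(T,c)$ has $\alpha_{n-1}(b)\ge cT$. Thus $g=b'b^{-1}$, with $b,b'\in B(T,c)$, satisfies $\|g\|\le T^n$ and $\alpha_2(g)\le\alpha_1(b')\alpha_2(b^{-1})\le1/c$. The same holds for $g^{-1}$. Therefore
\begin{equation}\label{majorant}
F\le f_n\quad\text{with}\quad C=1/c,\quad s=R^nq^{n+1}.
\end{equation}

\subsection{The finite places}

For monic $P\in\Z[z]$ of degree $m$, let $h_P(d)$ be the number of $C_P$-stable lattices that contain $\Z^m$ with index $d$. This is a multiplicative function of $d$. Let $\nu_p(P)$ be the number of distinct roots of $P$ in $\F_p$.

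\begin{lemma}\label{lem:local}
The push-forward under $\chi$ of Haar measure on $M_m(\Z_p)$ has a continuous density $\beta_p$, and
\begin{equation}\label{beta}
\beta_p(P)=1+\frac{\nu_p(P)-1}{p}+O\Big(\frac1{p^2}+\frac{1_{p\mid\disc P}}{p}\Big).
\end{equation}
Moreover
\begin{equation}\label{euler}
\prod_{j=1}^m(1-p^{-j})\sum_{i\ge0}\frac{h_P(p^i)}{p^i}\le\beta_p(P),
\end{equation}
with equality if $\disc P\neq0$.
\end{lemma}

\begin{proof}
In characteristic zero the map $\chi$ is flat and its fibres have rational singularities \cite{Ko,He}. For such a map, \cite[Theorem A]{CGH}, which builds on \cite{AA}, states that the density is continuous and that the numbers
\[
p^{-i(m^2-m)}\#\{Y\bmod p^i:\chi(Y)\equiv P\}
\]
differ from their value at $i=1$ by $O(1/p)$, uniformly in $p$, $i$ and $P$. They tend to $\beta_p(P)$, and by Hensel's lemma they are independent of $i$ if $p\nmid\disc P$. By Reiner's formula \cite{Re}, the value at $i=1$ is
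\[
\prod_{j=1}^m(1-p^{-j})\prod_{Q^l\|P}\prod_{j=1}^l(1-p^{-j\deg Q})^{-1},
\]
where $Q$ runs over the irreducible factors of $P$ modulo $p$. This proves \eqref{beta}.

In \eqref{orb} take $H$ and $\Phi$ to be the characteristic functions of $M_m(\Z_p)$ and $\Z_p^m$. The cosets $\GL_m(\Z_p)g$ in the support of the integrand correspond to the $C_P$-stable lattices $g^{-1}\Z_p^m\supseteq\Z_p^m$. Each contributes $|\det g|_p\vol\GL_m(\Z_p)$. So the left hand side of \eqref{euler} is $\Or_P(H)$. As a function of $P\in\Z_p[z]$ this is lower semicontinuous and agrees with $\beta_p$ almost everywhere, which gives the inequality. Where $\disc P\ne0$, the map $\chi$ is a submersion along the whole compact fibre, so $\Or_P(H)$ is continuous there.
\end{proof}

\section{Regular matrices}\label{sec:regular}

\begin{prop}\label{prop:regular}
Let $m\ge2$ and $Z\ge2$, and let $P\in\Z[z]$ be monic of degree $m$. Let $H\ge0$ be a bounded measurable function on the real matrices with characteristic polynomial $P$, supported in $\|Y\|\le Z$. Put
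\[
\Theta(x)=\sum_{\substack{Y\in M_m(\Z)\ \mathrm{regular}\\ \chi(Y)=P}}H(x^{-1}Yx).
\]
{\rm(a)} Uniformly in $P$ and $H$, we have $\int_{X_m(Z)}\Theta\ll(\log Z)^K\Or_P(H)$.

\noindent{\rm(b)} If $P$ is irreducible, then $\Theta$ is supported in $X_m(KZ^{m-1})$, and
\[
\int_{X_m}\Theta=\vol(X_m)\,\Or_P(H)\prod_p\beta_p(P),
\]
where the product is taken in increasing order of $p$.
\end{prop}

\begin{proof}
Let $\Phi$ be the characteristic function of the unit ball in $\R^m$. For $t>0$ put
\[
\psi(t)=\int_{|\det g|=1}H(gC_Pg^{-1})\Phi(t^{1/m}ge)\dd g .
\]
By \eqref{orb} we have $\int_0^\infty\psi=\Or_P(H)\int\Phi$. If $\psi(t)\ne0$, then $t=|\det(v,Yv,\dots,Y^{m-1}v)|$ for some $\|v\|\le1$ and $\|Y\|\le Z$, so that $t\le Z^{m^2}$.

Under \eqref{cyclic}, the integral cyclic pairs $(Y,v)$ with $\chi(Y)=P$ correspond to the nonsingular $g\in M_m(\Z)$ for which $g^{-1}\Z^m$ is $C_P$-stable. The group $\SL_m(\Z)$ acts freely on these. It has $h_P(d)$ orbits of determinant $d$, and as many of determinant $-d$. Unfolding gives, for $u>0$,
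\begin{equation}\label{unfold}
\int_{X_m}\sum_{Y}H(x^{-1}Yx)\sum_{\substack{v\in\Z^m\\ \text{cyclic for }Y}}\Phi(u^{-1/m}x^{-1}v)\dd x=\sum_{d\ge1}h_P(d)\psi(d/u).
\end{equation}
If $x\in X_m(Z)$, then $x^{-1}\Z^m$ has a fundamental domain of diameter $O(Z)$. The non-cyclic vectors lie in at most $m$ hyperplanes. So for $u\ge Z^m$ the sum over $v$ equals
\begin{equation}\label{vsum}
u\big(1+O(Zu^{-1/m})\big)\textstyle\int\Phi,
\end{equation}
uniformly in $Y$.

Let $U$ be a large constant multiple of $Z^m$, and integrate \eqref{unfold} against $\mathrm du/u^2$ over $[U,2U]$. Since $\int\psi(d/u)u^{-2}\dd u=d^{-1}\int\psi$, we obtain
\[
\int_{X_m(Z)}\Theta\ll\Or_P(H)\sum_{d\le2UZ^{m^2}}\frac{h_P(d)}d\le\Or_P(H)\prod_{p\le2UZ^{m^2}}\Big(1+\frac Kp\Big)
\]
by Lemma \ref{lem:local}. This proves (a).

Now let $P$ be irreducible, so that every nonzero integral vector is cyclic. If $\Theta(x)\ne0$, applying the powers of $x^{-1}Yx$ to a shortest vector of $x^{-1}\Z^m$ shows that $x\in X_m(KZ^{m-1})$. By \eqref{vsum}, the left hand side of \eqref{unfold} is therefore $(1+o(1))\,u\int\Phi\int\Theta$ as $u\to\infty$. Integrate against $u^{-1-z}\dd u$ over $u\ge1$, where $z>1$. The right hand side becomes $\sum_dh_P(d)d^{-z}\int_0^d\psi(t)t^{z-1}\dd t$. Letting $z\to1^+$, we find
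\[
\int_{X_m}\Theta=\Or_P(H)\lim_{z\to1^+}(z-1)\sum_dh_P(d)d^{-z}.
\]
At the primes $p\nmid\disc P$, this Dirichlet series has the same Euler factors as the Dedekind zeta function of $\Q[z]/(P)$. Its other factors converge at $1$. By Mertens' theorem for this field, the limit is $\prod_p(1-p^{-1})\sum_ih_P(p^i)p^{-i}$. Now (b) follows from the case of equality in \eqref{euler}.
\end{proof}

We apply this to $\delta=1+qY\in\Gamma_m(q)$. Write $\chi(Y)=z^m-a_1z^{m-1}+\dots+(-1)^ma_m$. The condition $\det\delta=1$ says that
\begin{equation}\label{relation}
a_1+qa_2+\dots+q^{m-1}a_m=0 .
\end{equation}
So $\chi(Y)=Q_a$ is parametrized by $a=(a_2,\dots,a_m)\in\Z^{m-1}$, and
\[
\chi(\delta)=P_a(z):=q^mQ_a\Big(\frac{z-1}q\Big).
\]
The numbers $q^ja_j$, $2\le j\le m$, are obtained from the $m-1$ middle coefficients of $P_a$ by a fixed unimodular affine transformation. Hence
\begin{equation}\label{box}
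\Or_{P_a}(f_m)\ne0\quad\Longrightarrow\quad a_j\ll s/q^j\quad(2\le j\le m).
\end{equation}
Let $g_0$ be the matrix with columns $(1+qC_{Q_a})^je$ for $0\le j<m$. Then $1+qC_{Q_a}=g_0C_{P_a}g_0^{-1}$, $g_0e=e$ and $\det g_0=q^{m(m-1)/2}$. Substituting $g\mapsto gg_0^{-1}$ in \eqref{orb}, we obtain for any $F\ge0$ on $G_m$
\begin{equation}\label{scaling}
\Or_{Q_a}\big(Y\mapsto F(1+qY)\big)=q^{-m(m-1)/2}\,\Or_{P_a}(F).
\end{equation}

\section{The remaining matrices}\label{sec:singular}

\begin{lemma}\label{lem:eigen}
Let $q>C+1$. Suppose that $\delta\in\Gamma_m(q)$ is not regular and has a conjugate $g\in\Sh_m(s)$. Then $\dim\ker(\delta-1)\ge2$.
\end{lemma}

\begin{proof}
Some eigenvalue $\theta$ has an eigenspace of dimension at least $2$, and so do all its Galois conjugates. By the min-max principle, they all have modulus at most $\alpha_2(g)\le C$. Thus all conjugates of the algebraic integer $(\theta-1)/q$ have modulus less than $1$, and $\theta=1$.
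\end{proof}

\begin{lemma}\label{lem:siegel}
Let $2\le k\le n$ and $0\le l\le k$. For measurable $\varphi\ge0$ on $M_{k\times l}(\R)$ and $0<\tau_0<\tau_1$ we have
\[
\int_{\tau_0}^{\tau_1}\int_{X_k}\sum_{\substack{b\in M_{k\times l}(\Z)\\ \operatorname{rank}b=l}}\varphi(\tau x^{-1}b)\dd x\ \tau^{kl}\,\frac{\mathrm d\tau}\tau\ll\Big(1+\log\frac{\tau_1}{\tau_0}\Big)\int\varphi .
\]
\end{lemma}

\begin{proof}
For $l<k$ the inner integral equals $\vol(X_k)\tau^{-kl}\int\varphi$, by the mean value theorem of Siegel and Rogers \cite{Ro}. Let $l=k$, and let $N_k(d)$ be the number of sublattices of index $d$ in $\Z^k$. Unfolding and substituting $u=\tau^kd$, we see that the left hand side equals
\[
\frac1k\int_0^\infty\int_{|\det g|=1}\varphi(u^{1/k}g)\sum_{u\tau_1^{-k}\le d\le u\tau_0^{-k}}\frac{N_k(d)}{d^k}\dd g\ u^{k-1}\dd u .
\]
The claim follows from $\sum_{d\le D}N_k(d)\ll D^k$.
\end{proof}

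\begin{prop}\label{prop:singular}
Fix $A\ge1$. For $1\le m\le n$ and $2\le s,Z\le q^A$ we have
\begin{equation}\label{total}
\int_{X_m(Z)}\sum_{\delta\in\Gamma_m(q)}f_m(x^{-1}\delta x)\dd x\ll_{A,C}L^K\Big(1+\Big(\frac s{q^{m+1}}\Big)^{m-1}\Big).
\end{equation}
The contribution of the $\delta\ne1$ that are not regular satisfies the same bound with an additional factor $q^{-2}$.
\end{prop}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. The identity contributes $O(1)$. By Proposition \ref{prop:regular}(a), \eqref{HC1}, \eqref{box} and \eqref{scaling}, the regular $\delta$ contribute
\[
\ll L^Kq^{-m(m-1)/2}\prod_{j=2}^m\Big(1+\frac s{q^j}\Big).
\]
This is $\ll L^K(s/q^{m+1})^{m-1}$ if $s\ge q^m$, and hence $\ll L^K$ if $s\le q^m$.

It remains to prove the last assertion. By Lemma \ref{lem:eigen} we may assume that $\ker(\delta-1)$ has dimension $k$ with $2\le k\le m-1$. Put $r=m-k$. The group $\SL_m(\Z)$ is transitive on rational subspaces of dimension $k$. So we can unfold the sum over the kernel and assume that
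\[
\delta=\begin{pmatrix}1_k&qb\\0&\delta_0\end{pmatrix},\qquad\delta_0=1+qY_0\in\Gamma_r(q),\quad b\in M_{k\times r}(\Z),
\]
where $b$ is injective on $\ker Y_0$. The new domain of integration is covered by the points
\[
x=\begin{pmatrix}1_k&\xi\\0&1_r\end{pmatrix}\begin{pmatrix}t^rx_1&0\\0&t^{-k}x_2\end{pmatrix}\kappa
\]
with $\xi\in M_{k\times r}(\R/\Z)$, $x_1\in X_k$, $x_2\in X_r$, $t>0$ and $\kappa\in\SO_m$. The measure is a constant multiple of $t^{-mkr-1}\dd\xi\dd x_1\dd x_2\dd t\dd\kappa$. Up to conjugation by $\kappa$,
\begin{equation}\label{conj}
x^{-1}\delta x=\begin{pmatrix}1_k&\tau x_1^{-1}(b-\xi Y_0)x_2\\0&x_2^{-1}\delta_0x_2\end{pmatrix},\qquad\tau=qt^{-m},
\end{equation}
and $t^{-mkr}=q^{-kr}\tau^{kr}$.

We next restrict $t$ and $x_2$. Since $x\in X_m(Z)$, every sublattice of $x^{-1}\Z^m$ has covolume at least $q^{-O(1)}$ in its span. The kernel of $x^{-1}Yx$ in this lattice has covolume $t^{-kr}$. The quotient is $t^kx_2^{-1}\Z^r$, and $x^{-1}Yx$ maps it onto a sublattice of covolume at most $s^rt^{kr}$. It follows that $q^{-A'}\le\tau\le q^{A'}$ and $x_2\in X_r(q^{A'})$, for some $A'$ depending only on $A$ and $n$. We drop all other restrictions on $x$.

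Fix $\delta_0$ and $x_2$, and let $l=\dim\ker Y_0$. We have $l\le k$, since $b$ is injective on $\ker Y_0$. Choose a basis of $\Z^r$ whose first $l$ vectors span $\ker Y_0$, and write $b=(b',b'')$ and $Y_0=(0,Y_0'')$ accordingly. The matrix $Y_0''$ has full column rank, so $\xi Y_0''$ is uniformly distributed modulo $1$. Thus the sum over $b''$ and the integral over $\xi$ combine to an integral over $M_{k\times(r-l)}(\R)$, which absorbs $\tau^{k(r-l)}$. The matrix $b'$ has rank $l$, and we apply Lemma \ref{lem:siegel} to the variables $b'$, $x_1$, $\tau$. The result is $O(Lq^{-kr})$ times the integral of $f_m$ over the upper right block in \eqref{conj}.

By \eqref{HC2} and the induction hypothesis, the total for this value of $k$ is
\begin{align*}
&\ll L^Kq^{-kr}\int_{X_r(q^{A'})}\sum_{\delta_0\in\Gamma_r(q)}f_r(x_2^{-1}\delta_0x_2)\dd x_2\\
&\ll L^Kq^{-kr}\Big(1+\Big(\frac s{q^{r+1}}\Big)^{r-1}\Big)=L^K\Big(q^{-kr}+q^{-k}\Big(\frac s{q^{m+1}}\Big)^{r-1}\Big).
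\end{align*}
Since $k\ge2$, this completes the proof.
\end{proof}

\section{The singular series}\label{sec:series}

In this section we prove Theorem \ref{thm:main}. Implied constants may depend on $R$ and $c$. By \eqref{majorant} and Proposition \ref{prop:singular}, the $\delta\ne1$ that are not regular contribute $O(L^Kq^{-2})$. To treat the regular ones, put $N=n(n-1)/2$ and
\[
w(a)=q^{-N}\Or_{P_a}(F),\qquad w_0=q^{1-n^2}\vol(B)\ll1 .
\]
We regard $w$ as a measure on $\Z^{n-1}$. By \eqref{HC1} and \eqref{box} we have $w(a)\ll L^Kq^{-N}$, and $w$ is supported in a box $a_j\ll q^{n+1-j}$.

By Proposition \ref{prop:regular} and \eqref{scaling}, the regular $\delta$ with polynomial $P_a$ always contribute $O(L^Kw(a))$. If $Q_a$ is irreducible, they contribute exactly
\begin{equation}\label{exact}
\omega\,w(a)\prod_p\beta_p(Q_a).
\end{equation}
Indeed $\|x^{-1}Yx\|\ll q^n$, so in this case the integrand is supported in $X(q^{n^2})$.

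\subsection{Equidistribution of the polynomials}

\begin{lemma}\label{lem:equi}
Every residue class in $\Z^{n-1}$ to a modulus $W\le q^{1/2}$ has $w$-measure $W^{1-n}(w_0+O(q^{-1/3}))$.
\end{lemma}

\begin{proof}
By \eqref{orb} and the definition of $F$, the quantity $\vol(B)\Or_P(F)$ is a convergent integral of a semialgebraic function with parameters $(P,T)$. Such an integral is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$, by \cite{CM}. Hence \cite{vdDM} its restriction to any line in the space of polynomials has $O(1)$ intervals of monotonicity, uniformly in the line and in $T$.

So, in any one of the variables $a_j$, the sum of $w$ over a progression modulo $W$ differs from $W^{-1}$ times the integral by $O(\sup w)$. We apply this to each variable in turn. The box has volume $O(q^N)$ and its sides have length $\gg q$, so the total error is $O(W^{1-n}L^KW/q)$. Finally, by \eqref{fubini} and $\int F=\vol(B)$,
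\[
\int_{\R^{n-1}}w(a)\dd a=q^{-N-(2+\dots+n)}\vol(B)=w_0 .\qedhere
\]
\end{proof}

As $a$ runs over $\F_p^{n-1}$, the polynomial $Q_a$ runs over the affine hyperplane \eqref{relation}. If $p\mid q$, this consists of the monic polynomials whose roots have sum $0$. If $p\nmid q$, then after an affine change of variable it consists of those whose roots have product $1$. We need three facts, which hold uniformly in $q$ for all large $p$.

\begin{itemize}
\item[(i)] The mean of $\nu_p(Q_a)$ is $1+O(1/p)$. Indeed, for $z\in\F_p$ the condition $Q(z)=0$ defines a hyperplane, and it is parallel to \eqref{relation} for at most one $z$.
\item[(ii)] The proportion of $a$ with $p\mid\disc Q_a$ is $O(1/p)$, because the discriminant does not vanish identically on \eqref{relation} over $\overline\F_p$.
\item[(iii)] Each of the squarefree factorization types $(n)$, $(n-1,1)$ and $(2,1,\dots,1)$ occurs for a proportion $\gg1$ of the $a$. For $p\mid q$, translate the variable. For $p\nmid q$, choose the factor of largest degree $d$ last, and note that every element of $\F_p^\times$ is the norm of $\gg p^{d-1}$ elements of degree $d$.
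\end{itemize}

\subsection{Large primes}

We use the following case of \cite[Theorem 1.1]{LTZ}. Let $\varepsilon>0$. For all but $O_\varepsilon(D^\varepsilon)$ of the Galois extensions $E/\Q$ with group $S_n$ and absolute discriminant $D_E\le D$, the standard representation $\varrho$ of dimension $n-1$ satisfies
\begin{equation}\label{ltz}
\sum_{p\le t}\operatorname{tr}\varrho(\mathrm{Frob}_p)\ll_\varepsilon t\exp(-c_\varepsilon\sqrt{\log t})\qquad\text{for }t\ge(\log D_E)^{81n!/\varepsilon},
\end{equation}
where $c_\varepsilon>0$.

\begin{lemma}\label{lem:large}
There is a constant $K_1\ge2$ with the following property. Outside a set $\mathcal E$ with $w(\mathcal E)\ll_AL^{-A}$ for every $A$, the polynomial $Q_a$ is irreducible and, uniformly in $a$,
\[
\prod_{p>L^{K_1}}\beta_p(Q_a)=1+o(1).
\]
\end{lemma}

\begin{proof}
If all three types in (iii) occur modulo some primes, then $Q_a$ has Galois group $S_n$. Apply Lemma \ref{lem:equi} with $W=\prod_{p\le L/4}p$. It shows that the $a$ for which some type occurs at no prime $p\le L/4$ have measure $\ll\exp(-\eta L/\log L)$, for some $\eta>0$. We put these in $\mathcal E$.

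For the other $a$ in the support of $w$, the splitting field $E$ has $D_E\le q^K$. Taking $\varepsilon$ small, we get \eqref{ltz} for all but $O(q^{1/2})$ of these fields. A root of $P_a$ is a unit of $E$ whose conjugates have modulus between $s^{-1}$ and $s$. There are $O(L^{n!})$ such units in $E$, because there are only $O(1)$ units of degree at most $n!$ with all conjugates of modulus at most $2$. So the exceptional fields account for measure $O(L^Kq^{1/2-N})$, and we put the corresponding $a$ in $\mathcal E$ as well.

For $p\nmid\disc Q_a$ we have $\nu_p(Q_a)-1=\operatorname{tr}\varrho(\mathrm{Frob}_p)$, and only $O(L)$ primes divide $\disc Q_a$. The claim now follows from \eqref{beta}, \eqref{ltz} and partial summation.
\end{proof}

\subsection{Small primes}

Write $\Pi_y(a)=\prod_{p\le y}\beta_p(Q_a)$ and $y_1=L^{K_1}$.

\begin{lemma}\label{lem:small}
We have $\displaystyle\sum_aw(a)\Pi_{y_1}(a)=\frac{\vol(B)}{\omega V}+o(1)$.
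\end{lemma}

\begin{proof}
By \eqref{beta}, (i) and (ii), the function $\beta_p(Q_a)^2$ is bounded by a function of $a$ modulo $p$ with mean $1+O(p^{-2})$. The product of $\beta_p$ over any set of primes between $L/4$ and $y_1$ is $O(1)$. So Lemma \ref{lem:equi} gives
\begin{equation}\label{L2}
\sum_aw(a)\Pi_y(a)^2\ll1\qquad\text{uniformly for }y\le y_1 .
\end{equation}

Fix a large number $y_0$. Apply Lemma \ref{lem:equi} with the moduli $p$ and $pp'$, where $y_0<p,p'\le y_1$. By (i) and (ii) we get
\[
\sum_aw(a)\Big(\Big|\sum_{y_0<p\le y_1}\frac{\nu_p(Q_a)-1}p\Big|^2+\sum_{y_0<p\le y_1}\frac{1_{p\mid\disc Q_a}}p\Big)\ll\frac1{y_0}+o(1).
\]
By \eqref{beta}, it follows that $\Pi_{y_1}=\Pi_{y_0}(1+O(y_0^{-1/4}))$ outside a set of measure $O(y_0^{-1/2})+o(1)$. With \eqref{L2} and the Cauchy--Schwarz inequality this gives
\begin{equation}\label{L1}
\sum_aw(a)\,|\Pi_{y_1}(a)-\Pi_{y_0}(a)|\ll y_0^{-1/4}+o(1).
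\end{equation}

The finitely many functions $\beta_p$ with $p\le y_0$ are uniformly continuous. So by Lemma \ref{lem:equi}
\[
\sum_aw(a)\Pi_{y_0}(a)=w_0\prod_{p\le y_0}\bar\beta_p+o(1),\qquad\bar\beta_p=\int_{\Z_p^{n-1}}\beta_p(Q_a)\dd a .
\]
The left hand side of \eqref{relation} and $a_2,\dots,a_n$ are unimodular coordinates on the monic polynomials. Hence $\bar\beta_p$ is the density at $0$ of $(\det(1+qY)-1)/q$ for $Y\in M_n(\Z_p)$. If $p\mid q$, this polynomial is congruent to the trace modulo $p$, and $\bar\beta_p=1$. If $p\nmid q$, then
\[
\bar\beta_p=p^{1-n^2}\#\SL_n(\F_p)=\prod_{j=2}^n(1-p^{-j}).
\]
By \eqref{index}, $\prod_p\bar\beta_p=q^{n^2-1}/(\omega V)$, and the product converges uniformly in $q$. Now let first $q$ and then $y_0$ tend to infinity, and use \eqref{L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The $a\in\mathcal E$ contribute $O(L^Kw(\mathcal E))=o(1)$, both to the integral in the theorem and to the sum in Lemma \ref{lem:small}. By \eqref{exact} and Lemmas \ref{lem:large} and \ref{lem:small}, the other $a$ contribute $\vol(B)/V+o(1)$.
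\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The variance}

Let $\mathbb E_y$ denote the mean over $y\in\Gamma(q)\backslash G$. Unfolding gives $\mathbb E_y\mathcal N(x,y)=\lambda_B$ for every $x$, and
\begin{equation}\label{second}
\mathbb E_y\,\mathcal N(\mathcal N-1)=\lambda_B\sum_{1\ne\delta\in\Gamma(q)}F(x^{-1}\delta x).
\end{equation}
As $\Gamma(q)$ is normal in $\Gamma$, this depends only on the image of $x$ in $X$. We have $\vol X(q^{n^2})\to\omega$. So by Theorem \ref{thm:main} the mean of \eqref{second} over $x$ is $\lambda_B(\lambda_B+o(1))$. This proves Theorem \ref{thm:poisson}.

\subsection{Optimal lifting}

We now prove Theorem \ref{thm:lift}. Fix an open symmetric neighbourhood $U$ of $1$ in $G$ such that $\|u\|\le2$ on $U$ and $U^2\cap\Gamma=\{1\}$. Its image in $X$ lies in $X(q^{n^2})$.

(a) Let $T=Rq^{1+1/n}$ and $B=B(T/4,1/2)$, so that $\lambda_B\asymp R^{n(n-1)}$. By Theorem \ref{thm:poisson}, for $q\ge q_0(R)$ there is $x\in U$ with
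\[
\mathbb E_y(\mathcal N(x,y)-\lambda_B)^2\ll\lambda_B .
\]
Suppose that the class of $\gamma_0\in\Gamma$ has no lift of norm at most $T$. Then $\mathcal N(x,y)=0$ for all $y\in\Gamma(q)\gamma_0U$. These sets are disjoint for distinct classes, and each has probability $\gg1/V$. Hence $(1-\mathfrak p)\lambda_B^2\ll\lambda_B$, as claimed.

(b) Fix $c\le1/2$, and let $B=B(T,c)$ and $B'=B(4T,4^{-n}c)\supseteq UBU$. Let $\mathcal P$ be the number of ordered pairs of distinct elements of $\Gamma\cap B$ that are congruent modulo $q$. If $(\gamma,\delta\gamma)$ is such a pair and $x\in U$, then $x^{-1}\delta\gamma U\subseteq B'\cap x^{-1}\delta xB'$. For fixed $\delta$ these sets are disjoint, so
\[
\mathcal P\vol(U)\le\sum_{1\ne\delta\in\Gamma(q)}\vol(B'\cap x^{-1}\delta xB').
\]
We integrate over $x\in U$ and apply Theorem \ref{thm:main}. This gives $\mathcal P\ll T^{n(n-1)}(\lambda+o(1))$, with an implied constant independent of $c$.

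Applying \eqref{skew} to the disjoint sets $\gamma U$ shows that only $O(c^2T^{n(n-1)})$ elements of $\Gamma$ of norm at most $T$ lie outside $B$. The number of classes that meet $B$ is at least $\#(\Gamma\cap B)-\mathcal P$. Therefore
\[
\lambda\ge\mathfrak p\ge\lambda\big(1-O(c^2)-O(\lambda)-o(1)\big).
\]
Since $c$ can be arbitrarily small, this proves (b). \qed

\subsection{The density theorem}

We need two lemmas, both of a standard type. The first bounds the mass of a cusp form near the cusps.

\begin{lemma}\label{lem:mass}
Let $q$ be large, $2\le M\le q^{1/2}$ and $\varpi\in\mathcal F_q(M)$. Then at least half of the mass of $|\varpi|^2$ lies above $X(q^{n^2})$.
\end{lemma}

\begin{proof}
Let $\Psi(x)=(\varpi(\gamma x))_{\gamma\in\Gamma(q)\backslash\Gamma}$. Its entries are cusp forms for $\Gamma(q)$, and $|\Psi|$ and $|\nabla\Psi|$ are functions on $X$. Represent $x\notin X(q^{n^2})$ by a point $u\diag(y_1,\dots,y_n)\kappa$ of a Siegel set. The lattice $x^{-1}\Z^n$ has a basis of length $O(1/y_n)$, so $y_i/y_{i+1}\ge q^2$ for some $i$.

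Let $N_i$ be the unipotent radical of the parabolic subgroup of type $(i,n-i)$. Write $u=u_0u'$ with $u_0\in N_i(\R)$ and $u'$ in a bounded part of the Levi subgroup. By cuspidality, $\Psi$ has mean zero as a function of $u_0$ on the torus $N_i(q\Z)\backslash N_i(\R)$, which has side $q$. Its derivatives in $u_0$ are $O(q^{-2}|\nabla\Psi|)$. We apply Poincar\'e's inequality on this torus and integrate over the other variables. This bounds the mass in question by $O(q^{-2}\|\nabla\varpi\|_2^2)=O(M^2q^{-2})$.
\end{proof}

Let $\rho_j=(n+1-2j)/2$, and let $t_1(g),\dots,t_n(g)$ be the lengths of the Gram--Schmidt vectors of the columns of $g$. The spherical function is
\[
\phi_\mu(g)=\int_{\SO_n}\prod_jt_j(g\kappa)^{\mu_j-\rho_j}\dd\kappa .
\]
The spectral parameter of a cusp form satisfies
\begin{equation}\label{unitary}
\textstyle\sum_j\mu_j=0,\qquad\{\mu_j\}=\{-\bar\mu_j\},\qquad|\Re\mu_j|\le\frac{n-1}2 .
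\end{equation}
For $0<t<1$ put $g_t=t^{-1/n}\diag(1,\dots,1,t)$.

\begin{lemma}\label{lem:spherical}
There is $K_2=K_2(n)$ with the following property. Suppose that $\mu$ satisfies \eqref{unitary}, that $\|\mu\|\le M$ with $M\ge2$, and that $0<t_0\le M^{-K_2}$. Then, with $\sigma=\max_j|\Re\mu_j|$,
\[
\int_{t_0/2}^{2t_0}|\phi_\mu(g_t)|^2\,\frac{\mathrm dt}t\gg M^{-K}t_0^{\,n-1-2\sigma}.
\]
\end{lemma}

\begin{proof}
Let $A$ be the upper left $n\times n$ block of a Haar random element of $\mathrm O_{n+1}$ with last row $(v_1,\dots,v_{n+1})$. The law of $A$ is bi-invariant under $\mathrm O_n$. Its singular values are $1,\dots,1,t$, where $t=|v_{n+1}|$ has density proportional to $(1-t^2)^{(n-2)/2}$. The variables
\[
t_j(A)^2=\sum_{i>j}v_i^2\Big/\sum_{i\ge j}v_i^2
\]
are independent, and have beta distributions with parameters $(\frac{n+1-j}2,\frac12)$. We compute the mean of $\prod_jt_j(A)^{z-(n+1)/2+\mu_j-\rho_j}$ in two ways. For $\Re z$ large this gives
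\[
\int_0^1\Lambda(t)t^z\,\frac{\mathrm dt}t=c_n\prod_{j=1}^n\frac{\Gamma(\frac12(z+\mu_j))}{\Gamma(\frac12(z+\mu_j+1))},\qquad\Lambda(t)=t^{\frac{1-n}2}(1-t^2)^{\frac{n-2}2}\phi_\mu(g_t),
\]
with a constant $c_n>0$.

By \eqref{unitary} we may assume that $\Re\mu_1=-\sigma$. Let $\psi_0(y)=M\psi_\ast(M\log y)$, where $\psi_\ast\ge0$ is a fixed smooth function of integral $1$ supported close to $0$. Its Mellin transform satisfies $|\hat\psi_0(-\mu_1)|\ge1/2$. Put $\psi_1=\prod_{j\ge2}(\mu_j-y\partial_y)\psi_0$; this use of differential operators follows \cite{Bl}. By Mellin inversion,
\[
\int\Lambda(t)\psi_1\Big(\frac{t_0}t\Big)\frac{\mathrm dt}t=\frac{c_n}{2\pi i}\int\frac{\Gamma(\frac{z+\mu_1}2)}{\Gamma(\frac{z+\mu_1+1}2)}\prod_{j\ge2}\frac{2\Gamma(1+\frac{z+\mu_j}2)}{\Gamma(\frac{z+\mu_j+1}2)}\,\hat\psi_0(z)\,t_0^{-z}\dd z .
\]
Shift the contour to $\Re z=\sigma-1$. The only pole crossed is the simple one at $z=-\mu_1$. Since $\Re(\mu_j-\mu_1)\ge0$, Stirling's formula shows that its residue has size $\gg t_0^{-\sigma}$. The remaining integral is $O(M^Kt_0^{1-\sigma})$, which is negligible if $K_2$ is large. As $\psi_1\ll M^K$, the lemma follows from the Cauchy--Schwarz inequality.
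\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
We may assume that $\sigma\le(n-1)/2$. If $q$ is bounded by a fixed power of $M$, any bound for $\#\mathcal F_q(M)$ that is polynomial in $q$ and $M$ suffices, for instance \cite[Theorem 1.1]{ABN}. So we may assume that Lemma \ref{lem:mass} applies, and that Lemma \ref{lem:spherical} applies with $t_0=q^{-n-1}\asymp V^{-1/(n-1)}$.

Choose a bi-$\SO_n$-invariant probability density $\psi\ll M^K$ on $G$, supported so close to $\SO_n$ that $|\int\psi\phi_\mu|\ge1/2$ for $\|\mu\|\le M$. For $t_0/2\le t\le2t_0$ put
\[
f(g)=\int_{\SO_n}\psi(g\kappa g_t^{-1})\dd\kappa .
\]
This function is supported in $B=B(4q^{1+1/n},c)$ for some $c=c(n)$. If $\kappa$ and $\kappa'$ both contribute to $f(g)$, then $g_t\kappa^{-1}\kappa'g_t^{-1}$ is bounded. So the last column of $\kappa^{-1}\kappa'$ is within $O(t)$ of the last coordinate axis. Hence $f\ll M^Kt^{n-1}\ll M^K/V$.

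Convolution with $f$ multiplies $\varpi$ by $\phi_\mu(g_t)\int\psi\phi_\mu$, where $\mu=\mu_\varpi$. By Bessel's inequality,
\begin{align*}
\sum_{\varpi\in\mathcal F_q(M)}|\phi_{\mu_\varpi}(g_t)|^2|\varpi(x)|^2&\ll\int_{\Gamma(q)\backslash G}\Big(\sum_{\gamma\in\Gamma(q)}f(x^{-1}\gamma y)\Big)^2\dd y\\
&\ll\frac{M^K}V\,\mathbb E_y\,\mathcal N(x,y)^2 .
\end{align*}
We integrate over the points $x\in\Gamma(q)\backslash G$ above $X(q^{n^2})$, a set of volume $\asymp V$. By Lemma \ref{lem:mass} and Theorem \ref{thm:poisson}, we obtain $\sum_\varpi|\phi_{\mu_\varpi}(g_t)|^2\ll M^K$. Integrating over $t$ and applying Lemma \ref{lem:spherical}, we conclude that
\[
\sum_{\varpi\in\mathcal F_q(M)}V^{\frac{2\sigma_\varpi}{n-1}}\ll M^KV .
\]
This implies the theorem.
\end{proof}

\end{document}
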